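\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\done}{\hfill $\Box$\bigskip}

\begin{document}

\title[Perfect Homomorphisms]{On Perfect Homomorphisms with Vanishing
Andr\'e-Quillen Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the Noetherian hypothesis from Quillen's characterization of
complete intersections and from its later strengthenings. A perfect
homomorphism of arbitrary commutative rings is shown to be a complete
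intersection at a prime as soon as one Andr\'e-Quillen homology group of
degree at least two vanishes there, or the conormal module has finite flat
dimension there. The argument is short and is the same in every
characteristic. For bounded simplicial commutative rings it also gives a
sharp vanishing theorem covering characteristic zero, where the algebraic
analogue of Serre's theorem fails: if the target has no homotopy above
degree $h$, then homology which vanishes eventually vanishes above degree
$2h+1$.
\end{abstract}

\maketitle

\section{Introduction}

The cotangent complex $L_{S|R}$ of a homomorphism of commutative rings
$R\to S$ has homology groups $D_s(S|R;M)=\pi_s(M\otimes_S L_{S|R})$,
introduced by M. Andr\'e \cite{And} and D. Quillen \cite{Qui}. Three
theorems describe how these groups detect complete intersections among the
homomorphisms of finite flat dimension between Noetherian rings.
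L. Avramov \cite{Avr} proved Quillen's conjecture that vanishing in all
large degrees is enough; the rational case is due to Avramov and
S. Halperin \cite{AH}. B. Briggs \cite{Bri} proved the conjecture of
W. Vasconcelos \cite{Vas} that finite projective dimension of the conormal
module is enough. Briggs and S. Iyengar \cite{BI} then proved a theorem
containing both, by which vanishing in a single degree is enough.

The notions involved are not Noetherian ones. Perfect and complete
intersection morphisms were defined for all schemes in \cite{SGA}, as was
the cotangent complex in \cite{Ill}. Our first aim is to prove the three
theorems in that generality.

\begin{definition}
Let $R\to S$ be a map of simplicial commutative rings, for instance of
ordinary ones. Suppose it factors through a map
$P=R[x_1,\dots,x_m]\to S$ which is onto on $\pi_0$.
\begin{itemize}
\item[(1)] $R\to S$ is {\bf perfect} if $S$ is a perfect $P$-module. For
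ordinary rings this means that $S$ has a finite resolution by finitely
generated projective $P$-modules.
\item[(2)] If the rings are ordinary and $S=P/I$, then $R\to S$ is a
{\bf complete intersection at} a prime $\q$ of $S$ if $I_\q$ is generated
by a finite sequence whose Koszul complex over $P_\q$ has no homology in
positive degrees. It is a {\bf local complete intersection} if $I$ has
such generators on a neighborhood of each prime containing it.
\end{itemize}
\end{definition}

For Noetherian $R$, the perfect homomorphisms are those of finite type and
finite flat dimension. Every finitely presented algebra over a valuation
ring is perfect, because $P$ is then coherent and of finite weak global
dimension \cite{Gla}. We write $\F(\q)$ for the residue field at $\q$.

\begin{theorem}\label{main}
Let $R\to S=P/I$ be a perfect homomorphism of arbitrary commutative rings,
and let $\q$ be a prime of $S$. The following conditions are equivalent:
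\begin{itemize}
\item[(1)] $R\to S$ is a complete intersection at $\q$;
\item[(2)] $D_s(S|R;\F(\q))=0$ for all $s\geq 2$;
\item[(3)] $D_s(S|R;\F(\q))=0$ for one $s\geq 2$;
\item[(4)] $(I/I^2)_\q$ has finite flat dimension over $S_\q$;
\item[(5)] $(\tau_{\leq s}L_{S|R})_\q$ has finite flat dimension over
$S_\q$ for one $s\geq 1$.
\end{itemize}
\end{theorem}

Passage to a limit does not reduce this to the Noetherian case, since the
exactness of a finite free complex need not descend to a Noetherian
subring. Even the case $s=2$ of (3) needs an argument: over a general ring
the first Koszul homology of a sequence can vanish while a higher one does
not \cite{Kab}. An example in Section 5 shows that ``perfect'' cannot be
weakened to ``finitely presented and of finite flat dimension''.

\begin{corollary}\label{cor}
A finitely presented homomorphism of commutative rings is a local complete
intersection if and only if it has finite flat dimension and its cotangent
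complex is perfect.
\end{corollary}

{\em Proof.} For a local complete intersection, $S$ is locally resolved
over $P$ by a Koszul complex and $L_{S|P}\simeq\Sigma I/I^2$ with $I/I^2$
finitely generated projective. This gives both conditions. Conversely, if
$L_{S|R}$ is perfect then so is $L_{S|P}$, and $S$ is pseudo-coherent over
$P$ by Lemma \ref{fin} below. The Koszul resolution of $S$ over
$P\otimes_RS$ shows that $S$ has finite flat dimension over $P$. So
$R\to S$ is perfect, and Theorem \ref{main} applies at each prime. The map
from the resulting Koszul complex to $S$ has perfect cofibre, so it remains
an equivalence on a neighborhood of that prime. \done

Our second aim concerns the program of J. Turner \cite{Tur1}, \cite{Tur2},
who carried Quillen's problem over to simplicial commutative rings. He
proved the following analogue of a theorem of Serre.

\begin{theorem}[Turner]\label{turner}
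Let $A$ be a simplicial commutative algebra over a field $\F$ of positive
characteristic, with $\pi_0A=\F$. If $\pi_*A$ and $D_*(A|\F;\F)$ have
finite total dimension, then $D_s(A|\F;\F)=0$ for $s\geq2$.
\end{theorem}

Turner observed that this fails rationally, and so restricted his vanishing
conjecture to non-zero characteristic. The next result measures the
failure. We call a simplicial ring, or a module, {\em bounded} if its
homotopy vanishes in all large degrees.

\begin{theorem}\label{simp}
Let $R\to S$ be a perfect map of simplicial commutative rings. Suppose that
$R$ is bounded and that $\pi_sS=0$ for $s>h$. Let $\q$ be a prime of
$\pi_0S$ with $D_s(S|R;\F(\q))=0$ for $s\gg0$. Then:
\begin{itemize}
\item[(1)] $D_s(S|R;\F(\q))=0$ for $s>2h+1$;
\item[(2)] $\sum_{s\geq2}\dim D_s(S|R;\F(\q))\leq h$;
\item[(3)] $D_s(S|R;\F(\q))=0$ for all $s\geq2$, if $h\leq1$ or if
$\F(\q)$ has positive characteristic.
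\end{itemize}
For each even $h$, the bounds in (1) and (2) are attained over $\Q$.
\end{theorem}

We should be clear about the limits of these results. For Noetherian rings,
Theorem \ref{main} is due to the authors cited above, and only the proof is
new. The positive characteristic part of Theorem \ref{simp} follows at once
from Theorem \ref{turner}, which we use nowhere else. Finally, we assume
finite flat dimension throughout. So we do not settle Quillen's other
conjecture, which omits that hypothesis; for its solution in positive
characteristic see T. Sch\"urg \cite{Sch}.

The heart of the paper is Theorem \ref{key}, which lets finite flat
dimension pass from $R$ to a Koszul complex, one equation at a time. The
plan of proving finiteness over the Koszul complex goes back to \cite{AH}
(see also \cite{Pol}), and the Atiyah class was brought to these questions
in \cite{BI}. In \cite{Bri} and \cite{BI} the conclusion is drawn from the
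structure theory of the homotopy Lie algebra. We use instead a direct
nilpotence argument with tensor powers of the Atiyah class.

\subsection*{Organization of this paper}

Section 2 collects what we need about modules and the cotangent complex.
Section 3 introduces exterior extensions and proves Theorem \ref{key}. In
Section 4 we apply it to finite algebras over a field of characteristic
zero. Section 5 compares the top homotopy groups of a ring and of a perfect
algebra over it, and completes the proofs of Theorems \ref{main} and
\ref{simp}.

\section{Homotopy Theory of Modules over Simplicial Commutative Rings}

From now on ``ring'' means simplicial commutative ring, unless it is called
ordinary. Modules are objects of the derived category, tensor products are
derived, and $\Sigma$ is the suspension. A module is {\em $n$-connective}
if its homotopy vanishes in degrees below $n$, and {\em connective} if it
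is $0$-connective. For a non-zero bounded module $M$ we put
$$
\tp M=\max\{s\mid \pi_sM\neq0\}.
$$
A ring $R$ is {\em local} if $\pi_0R$ is. A {\em local surjection} is a map
$R\to S$ of local rings which is onto on $\pi_0$. We then denote the common
residue field by $\F$.

An $S$-module $X$ has {\em flat dimension at most $e$} if
$\pi_s(M\otimes_SX)=0$ for all $s>e$ and all ordinary $\pi_0S$-modules $M$.
We say that $X$ has {\em finite flat dimension} if this holds for some $e$
and $X$ is $n$-connective for some $n\in\Z$. Such modules are closed under
suspensions, fibres and tensor products.

A module is {\em perfect} if it is a retract of a finite cell module. It is
{\em pseudo-coherent} if, for each $n$, it receives a map from a perfect
module with $n$-connective cofibre. Pseudo-coherence is preserved by base
change and has the two-out-of-three property in cofibration sequences. The
lowest homotopy group of a pseudo-coherent module is finitely generated.

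We use base change and localization for the cotangent complex freely,
together with the following standard facts. For (1) see \cite{Qui} or
\cite{Ill}, and for (2) see \cite[25.3.6.1]{Lur}. Part (3) follows by
cancelling unit entries in a complex of finite free modules.

\begin{proposition}\label{std}
\begin{itemize}
\item[(1)] Maps $R\to K\to S$ give a cofibration sequence
$$
S\otimes_KL_{K|R}\to L_{S|R}\to L_{S|K}.
$$
If $K$ is obtained from $R$ by attaching one $d$-cell, then
$L_{K|R}\simeq\Sigma^dK$.
\item[(2)] If the cofibre $C$ of the module map $R\to S$ is $n$-connective,
$n\geq1$, then $L_{S|R}$ is $n$-connective and the Hurewicz map
$\pi_n(S\otimes_RC)\to\pi_nL_{S|R}$ is an isomorphism.
\item[(3)] Over an ordinary local ring with residue field $\F$, a
pseudo-coherent module $X$ is represented by a {\em minimal} complex. This
is a bounded below complex of finite free modules whose differential has
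entries in the maximal ideal. Its rank in degree $s$ is
$\dim\pi_s(\F\otimes X)$.
\end{itemize}
\end{proposition}

The next lemma is also well known (see \cite{Lur}). We recall its proof.

\begin{lemma}\label{fin}
Suppose $\pi_0R\to\pi_0S$ is onto with finitely generated kernel. Then $S$
is pseudo-coherent over $R$ if and only if $L_{S|R}$ is pseudo-coherent
over $S$.
\end{lemma}

{\em Proof.} Let $B$ be obtained from $R$ by attaching finitely many cells
of positive dimension. Then $L_{B|R}$ is perfect. Also $B$ is
pseudo-coherent over $R$. Indeed, attaching a $d$-cell to a ring $B'$ gives
a ring whose word length filtration has layers
$B'\otimes_\Z \mathrm{Sym}^j(\Sigma^d\Z)$, and for $j\geq1$ these symmetric
powers are pseudo-coherent and $\max(j,d)$-connective.

Killing generators of the kernel gives such a $B$ with a map $B\to S$ which
is an isomorphism on $\pi_0$. Suppose its cofibre $C$ is $n$-connective,
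$n\geq1$. Then $\pi_nC\cong\pi_nL_{S|B}$ by \ref{std}(2). Under either
hypothesis one of $C$ and $L_{S|B}$ is pseudo-coherent, so this group is
finitely generated. Attaching finitely many $n$-cells to $B$ makes the
cofibre $(n+1)$-connective. Thus the cofibres of $B\to S$ and of
$S\otimes_BL_{B|R}\to L_{S|R}$ can be made as highly connective as we like,
and both conclusions follow. \done

We close this section with two criteria for a map to vanish on homotopy.
The second is a form of the ghost lemma \cite{Kel}.

\begin{lemma}\label{phantom}
Let $X\to Y$ be a map of $S$-modules, where $X$ has flat dimension at most
$e$ and $Y$ is $(e+1)$-connective. Then
$\pi_*(N\otimes_SX)\to\pi_*(N\otimes_SY)$ is zero for every connective
$S$-module $N$.
\end{lemma}

{\em Proof.} Fix $j$. The module $\tau_{<j-e}N$ has a finite Postnikov
tower, so $(\tau_{<j-e}N)\otimes_SX$ has no homotopy in degrees $\geq j$.
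Hence every class in $\pi_j(N\otimes_SX)$ comes from
$(\tau_{\geq j-e}N)\otimes_SX$. But $(\tau_{\geq j-e}N)\otimes_SY$ is
$(j+1)$-connective. \done

\begin{lemma}\label{ghost}
Let $R\to S$ be a local surjection for which $A=\F\otimes_RS$ is bounded,
and put $n=\tp A$. Let
$$
X_{n+1}\to X_n\to\cdots\to X_0
$$
be maps of $S$-modules, each of which becomes null on applying
$\F\otimes_S-$. Then $\pi_*(N\otimes_SX_{n+1})\to\pi_*(N\otimes_SX_0)$ is
zero for every $A$-module $N$.
\end{lemma}

{\em Proof.} Put $N^i=(\tau_{\geq i}A)\otimes_AN$, so that $N^0=N$ and
$N^{n+1}=0$. Since $\pi_0A=\F$, the cofibre $Q^i$ of $N^{i+1}\to N^i$ is a
sum of copies of $\Sigma^i\F\otimes_AN$. As an $S$-module it is therefore
restricted along $S\to\F$, and $Q^i\otimes_S-$ sends each of the given maps
to a null map. So the image in $\pi_*(N^i\otimes_SX_j)$ of a class of
$\pi_*(N^i\otimes_SX_{j+1})$ lifts to $\pi_*(N^{i+1}\otimes_SX_j)$. Apply
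this $n+1$ times. \done

\section{Exterior Extensions}

We first recall the Atiyah class \cite[IV.2.3]{Ill}. Let $B$ be an
$R$-algebra, replaced by a cell algebra, and let $\Delta_B$ be the kernel
of the multiplication $B\otimes_RB\to B$. Then
$L_{B|R}=\Delta_B/\Delta_B^2$, and we have an exact sequence of bimodules
\begin{equation}\label{pp}
0\to L_{B|R}\to (B\otimes_RB)/\Delta_B^2\to B\to0.
\end{equation}
Tensor it, on the right, with a $B$-module $X$. The connecting map
$$
\mathrm{at}_B(X):X\to\Sigma L_{B|R}\otimes_BX
$$
is $B$-linear and natural in $X$. A map of cell $R$-algebras $K\to S$
induces a map between the sequences (\ref{pp}). Consequently, for an
$S$-module $X$, the composite
\begin{equation}\label{nat}
X\xrightarrow{\mathrm{at}_K(X)}\Sigma L_{K|R}\otimes_KX
\longrightarrow\Sigma L_{S|R}\otimes_SX
\end{equation}
agrees with $\mathrm{at}_S(X)$ as a map of $K$-modules.

Call $R\to K$ an {\em exterior extension of degree $d$} if $K$ is obtained
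from $R$ by attaching one $d$-cell, where either $d=1$, or $d$ is odd and
$R$ is a field of characteristic zero. In this case
$L_{K|R}\simeq\Sigma^dK$, and the Atiyah class is a natural map
$$
\chi:X\to\Sigma^{d+1}X
$$
of $K$-modules. For $d=1$ it is a form of the operator of Gulliksen
\cite{Gul}.

\begin{lemma}\label{ext}
For an exterior extension $R\to K$ of degree $d$ and a $K$-module $X$,
there is a cofibration sequence
$$
K\otimes_RX\longrightarrow X\stackrel{\chi}{\longrightarrow}\Sigma^{d+1}X.
$$
\end{lemma}

{\em Proof.} By (\ref{pp}) it suffices to see that $\Delta_K\to L_{K|R}$ is
an equivalence. The cofibre of the module map $R\to K$ is $\Sigma^dR$. For
$d=1$ this holds because $K\simeq R\otimes_{\Z[x]}\Z$, and in the other
case because $\pi_*K$ is exterior on one generator. Hence
$\Delta_K\simeq\Sigma^dK$ as a left $K$-module. Let $y$ be the generator of
the cell. Its faces lie in $R$, so $1\otimes y-y\otimes1$ is a cycle of
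$\Delta_K$, and this cycle maps to the generator $dy$ of $L_{K|R}$. Our map
is thus an endomorphism of $\Sigma^dK$ which is onto on $\pi_d$, and so it
is multiplication by a unit. \done

\begin{theorem}\label{key}
Let $R\to K\to S$ be maps of rings whose composite is a local surjection,
with $R\to K$ an exterior extension of degree $d$. Suppose there is a map
$L_{S|R}\to G$ to a connective $S$-module of finite flat dimension such
that the composite
$$
\Sigma^dS\simeq S\otimes_KL_{K|R}\to L_{S|R}\to G
$$
is non-zero after applying $\F\otimes_S-$. If $\F\otimes_RS$ is bounded,
then so is $\F\otimes_KS$.
\end{theorem}

{\em Proof.} Put $A=\F\otimes_RS$, $n=\tp A$ and $N=\F\otimes_KS$. Then $N$
is a connective $A$-module. For an $S$-module $X$ write
$$
H_*(X)=\pi_*(\F\otimes_KX)=\pi_*(N\otimes_SX).
$$
The first description shows that $\chi$ acts on $H_*(X)$, naturally in $X$,
lowering degrees by $d+1$. We shall show that it acts nilpotently on
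$H_*(S)$. The main step is the following.
\medskip

{\em Claim.} For each $S$-module $X$ of finite flat dimension there are an
integer $m\geq1$ and a map of $S$-modules $\iota:X'\to X$ such that
\begin{itemize}
\item[(a)] $X'$ has finite flat dimension;
\item[(b)] $\F\otimes_S\iota$ is null;
\item[(c)] $\chi^mH_*(X)\subseteq\iota_*H_*(X')$.
\end{itemize}
\medskip

Let $E=\Sigma G$, which is $1$-connective, and let $u:\Sigma^{d+1}S\to E$
be the suspension of the composite in the statement. Following
$\mathrm{at}_S(X)$ by the map $\Sigma L_{S|R}\to E$ gives an $S$-linear map
$a(X):X\to E\otimes_SX$. By (\ref{nat}), $a(X)=(u\otimes X)\circ\chi$ as a
map of $K$-modules. Define $S$-linear maps
$$
a^m:X\to E^{\otimes m}\otimes_SX,\qquad
a^1=a(X),\quad a^{m+1}=a(E^{\otimes m}\otimes_SX)\circ a^m.
$$
Since $\chi$ commutes with all $K$-linear maps, induction on $m$ gives
\begin{equation}\label{power}
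a^m=\pm(u^{\otimes m}\otimes X)\circ\chi^m
\end{equation}
as maps of $K$-modules.

The connectivity of $E^{\otimes m}\otimes_SX$ tends to infinity with $m$.
By Lemma \ref{phantom} we can therefore fix an $m$ for which $a^m$ induces
zero on $H_*$. Desuspend $u^{\otimes m}$ to a map
$$
v:S\to\Sigma^{-m(d+1)}E^{\otimes m},
$$
and let $\iota:X'\to X$ be the fibre of $v\otimes X$. Then (a) holds
because $E$ and $X$ have finite flat dimension. By (\ref{power}),
$v\otimes X$ annihilates $\chi^mH_*(X)$, which gives (c). Finally,
$\F\otimes_Su$ is a non-zero map out of a one-dimensional $\F$-module, so
it is a split monomorphism. The same is then true of
$\F\otimes_S(v\otimes X)$, which gives (b). This proves the Claim.

Start from $X_0=S$ and apply the Claim $n+1$ times. We obtain maps
$X_{n+1}\to\cdots\to X_0$ and integers $m_0,\dots,m_n$; let $r$ be their
sum. By (c) and the naturality of $\chi$, the group $\chi^rH_*(S)$ lies in
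the image of $H_*(X_{n+1})$. By (b) and Lemma \ref{ghost}, that image is
zero. So $\chi^r=0$ on $H_*(S)$.

On the other hand, Lemma \ref{ext} gives exact sequences
$$
\pi_jA\longrightarrow H_j(S)\stackrel{\chi}{\longrightarrow}H_{j-d-1}(S).
$$
Thus $\chi$ is injective on $H_j(S)$ for $j>n$, and $\chi^r$ is injective
on $H_j(S)$ for $j>n+r(d+1)$. For such $j$ we conclude that
$\pi_jN=H_j(S)=0$. \done

Now let $R\to S$ be a local surjection with $S$ pseudo-coherent over $R$,
and let $J$ be the fibre of the module map $R\to S$. It is connective and
pseudo-coherent, so $\pi_0J$ has a finite minimal generating set
$f_1,\dots,f_c$. Attaching a $1$-cell along each $f_i$ in turn gives a
factorization
$$
R=K_0\to K_1\to\cdots\to K_c=K\to S
$$
through exterior extensions of degree $1$. We call $K$ the {\em Koszul
envelope} of $R\to S$. It has the following properties.
\begin{itemize}
\item[(K1)] As an $R$-module, $K$ is the Koszul complex on the images of
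the $f_i$ in $\pi_0R$. Thus $\pi_0K=\pi_0S$, and $K$ is bounded if $R$ is.
\item[(K2)] The cells give a basis of $D_1(S|R;\F)$, by \ref{std}(2).
Hence $D_s(S|K;\F)$ vanishes for $s\leq1$ and is isomorphic to
$D_s(S|R;\F)$ for $s\geq2$.
\item[(K3)] $L_{S|K}$ is pseudo-coherent over $S$, and $S$ is
pseudo-coherent over $K$, by Lemma \ref{fin} and \ref{std}(1).
\end{itemize}

\begin{corollary}\label{koszul}
Let $R\to S$ be a local surjection with $S$ perfect over $R$, and let $K$
be its Koszul envelope. Suppose there is a map $L_{S|R}\to G$ to a
connective $S$-module of finite flat dimension for which
$D_1(S|R;\F)\to\pi_1(\F\otimes_SG)$ is injective. Then $\F\otimes_KS$ is
bounded.
\end{corollary}

{\em Proof.} By \ref{std}(1), $L_{S|K_i}$ is the cofibre of the map
$\Sigma S^{\oplus i}\to L_{S|R}$ given by the first $i$ cells. It therefore
maps to the cofibre $G_i$ of $\Sigma S^{\oplus i}\to G$, which is
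connective and of finite flat dimension. By (K2) and the hypothesis, the
$(i+1)$-st cell has non-zero image in $\pi_1(\F\otimes_SG_i)$. So Theorem
\ref{key} applies to $K_i\to K_{i+1}\to S$. Since $\F\otimes_RS$ is
bounded, induction shows that each $\F\otimes_{K_i}S$ is bounded. \done

\section{The Homotopy and Homology of Finite Rational Algebras}

This section is needed only for Theorem \ref{simp}. In it $\F$ is a field
of characteristic zero, and $H^Q_s(A)$ denotes $D_s(A|\F;\F)$. Put
$$
w_s=\begin{cases} s & \text{for $s$ odd},\\ -(s+1)&\text{for $s$ even}.
\end{cases}
$$
The following proposition is the homological counterpart of theorems of
Halperin \cite{Hal} and Friedlander-Halperin \cite{FH} on elliptic spaces.
We obtain the finiteness step from Theorem \ref{key}. The counting that
follows it is theirs.

\begin{proposition}\label{rat}
Let $A$ be an $\F$-algebra with $\pi_0A=\F$, such that $\pi_*A$ and
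$H^Q_*(A)$ have finite total dimension. Put $e=\tp A$. Then:
\begin{itemize}
\item[(1)] $e=\sum_sw_s\dim H^Q_s(A)$;
\item[(2)] $H^Q_s(A)=0$ for $s>2e+1$, and $\dim H^Q_*(A)\leq e$;
\item[(3)] if $H^Q_1(A)=0$ and $e\leq1$, then $H^Q_*(A)=0$.
\end{itemize}
\end{proposition}

{\em Proof.} In characteristic zero we may replace $A$ by a commutative
differential graded algebra, and that by its minimal model. This is a free
graded-commutative algebra $\F[y_1,\dots,y_t]$ on a basis of $H^Q_*(A)$,
listed by non-decreasing degree, in which $\partial y_j$ is a decomposable
polynomial in $y_1,\dots,y_{j-1}$. Let $A_j$ be the quotient by
$y_1,\dots,y_{j-1}$. Then $y_j$ is a cycle of $A_j$, and
$A_{j+1}=\F\otimes_{\F[y_j]}A_j$.

We show inductively that each $A_j$ is bounded, and compute $\tp A_j$.
Suppose first that $y_j$ has odd degree $b$. The module $L_{A_j|\F}$ is
perfect and connective, and $y_j$ is non-zero in $H^Q_b(A_j)$. So Theorem
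\ref{key} applies to $\F\to\F[y_j]\to A_j$ with $G=L_{A_j|\F}$, and
$A_{j+1}$ is bounded. The exact sequence
$$
0\to\Sigma^bA_{j+1}\xrightarrow{y_j}A_j\to A_{j+1}\to0
$$
then gives $\tp A_j=\tp A_{j+1}+b$. If instead $y_j$ has even degree $a$,
the exact sequence
$$
0\to\Sigma^aA_j\xrightarrow{y_j}A_j\to A_{j+1}\to0
$$
shows that $A_{j+1}$ is bounded and that $\tp A_{j+1}=\tp A_j+a+1$. Since
$A_{t+1}=\F$, we obtain (1).

Rename the even generators $z_1,\dots,z_q$, with degrees
$a_1\geq\cdots\geq a_q$, and let $b_1\geq\cdots\geq b_p$ be the degrees of
the odd generators. Setting the odd generators equal to zero defines a map
onto $\F[z_1,\dots,z_q]$. It carries every boundary into the ideal
$\mathfrak a$ generated by the images of the $\partial y$, for $y$ an odd
generator. Since $A_j$ is bounded, an even generator $y_j$ has a power
which is a boundary in $A_j$. That power lies in the ideal generated by
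$\mathfrak a$ and the even generators preceding $y_j$. By induction on $j$,
every $z_i$ is nilpotent modulo $\mathfrak a$.

Now set $z_{i+1},\dots,z_q$ equal to zero. By Krull's height theorem, at
least $i$ of the generators of $\mathfrak a$ remain non-zero. They are
decomposable, so they have degree at least $2a_i$. Hence $p\geq q$ and
$b_i\geq2a_i+1$ for $i\leq q$. By (1),
\begin{equation}\label{sum}
e=\sum_{i\leq q}(b_i-a_i-1)+\sum_{i>q}b_i,
\end{equation}
and for $i\leq q$ we have $b_i-a_i-1\geq(b_i-1)/2\geq a_i\geq2$. It follows
that $e\geq2q+(p-q)=p+q$ and that no generator has degree above $2e+1$.
This is (2). If $H^Q_1(A)=0$, then each term of (\ref{sum}) is at least
$2$, which gives (3). \done

\section{The Top Homotopy of a Perfect Algebra}

One more ingredient is needed to pass from boundedness of $\F\otimes_KS$ to
information about $K$. Over a Noetherian ring it is supplied by an argument
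with associated primes. In general we use a prime minimal over the
annihilator of an element, a familiar substitute in the theory of finite
free resolutions (cf.\ \cite{Nor}).

\begin{lemma}\label{amp}
Let $K\to S$ be a map of bounded local rings which is an isomorphism on
$\pi_0$. Suppose that $S$ is pseudo-coherent over $K$ and that
$\F\otimes_KS$ is bounded. Then $\pi_*(\F(\wp)\otimes_KS)$ has finite total
dimension for every prime $\wp$ of $\pi_0K$, and for some $\wp$
$$
\tp S\geq\tp K+\tp(\F(\wp)\otimes_KS).
$$
\end{lemma}

{\em Proof.} By \ref{std}(3), $C=\pi_0K\otimes_KS$ is a perfect complex
over $\pi_0K$. This gives the first assertion.

Put $t=\tp K$ and $M=\pi_tK$. Choose $z\neq0$ in $M$ and a prime $\wp$
minimal over the annihilator of $z$. Localizing at $\wp$ keeps $z$ non-zero
and does not increase $\tp S$, so we may assume that $\wp$ is the maximal
ideal. Each element of $\wp$ now has a power which kills $z$. Hence each
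finitely generated ideal $\mathfrak b\subseteq\wp$ has a power which kills
$z$, and so $\mathfrak b$ itself kills a non-zero element of $M$.

Represent $C$ by a minimal complex $0\to C_e\to\cdots\to C_0\to0$ with
$C_e\neq0$, so that $e=\tp(\F(\wp)\otimes_KS)$. Taking for $\mathfrak b$
the ideal generated by the entries of the differential leaving $C_e$, we
find that
$$
\pi_e(M\otimes_KS)=H_e(M\otimes_{\pi_0K}C)\neq0.
$$
Consider the cofibration sequence
$$
\Sigma^tM\otimes_KS\to S\to(\tau_{<t}K)\otimes_KS.
$$
The $K$-module $S$ has flat dimension at most $e$, so the third term has no
homotopy in degrees $\geq t+e$. Therefore
$\pi_{t+e}S\cong\pi_e(M\otimes_KS)\neq0$. \done

Both main theorems begin with the same reduction. The module
$S\otimes_PL_{P|R}$ is finite free, so by \ref{std}(1) the groups
$D_s(S|R;\F(\q))$ and $D_s(S|P;\F(\q))$ agree for $s\geq2$. When the rings
are ordinary and $s\geq1$, the same free module is the fibre of
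$\tau_{\leq s}L_{S|R}\to\tau_{\leq s}L_{S|P}$. Also $P$ is bounded when $R$
is. We may therefore replace $R$ by $P$ and localize at $\q$. Thus in both
proofs $R\to S$ is a local surjection with residue field $\F=\F(\q)$, and
$S$ is a perfect $R$-module. We write $K$ for the Koszul envelope and $L$
for $L_{S|R}$. By Lemma \ref{fin}, $L$ is pseudo-coherent.
\bigskip

{\em Proof of Theorem \ref{main}.} If (1) holds, then $S$ is equivalent to
a ring obtained from $R$ by attaching $1$-cells. So $L$ is the suspension
of a finite free module, namely $\pi_1L=I/I^2$, and (2) and (4) follow.
Clearly (2) implies (3).

If (3) holds, the minimal complex representing $L$ is zero in degree $s$.
Then $\tau_{\leq s}L$ is the part of that complex in degrees below $s$,
which is perfect, and so (5) holds. Since
$\tau_{\leq1}L\simeq\Sigma I/I^2$, condition (4) also implies (5).

Assume (5), and put $G=\tau_{\leq s}L$. The fibre of $L\to G$ is
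$2$-connective, so $D_1(S|R;\F)\to\pi_1(\F\otimes_SG)$ is an isomorphism.
By Corollary \ref{koszul}, $\F\otimes_KS$ is bounded. By (K1) and (K3),
Lemma \ref{amp} applies to $K\to S$, and it gives $\tp K\leq\tp S=0$. So
the Koszul complex on the generators $f_1,\dots,f_c$ of $I$ has no homology
in positive degrees, which is (1). \done

{\em Proof of Theorem \ref{simp}.} If $\F$ has positive characteristic,
apply Theorem \ref{turner} to $\F\otimes_RS$. By base change we get
$D_s(S|R;\F)=0$ for $s\geq2$, and all three assertions hold. So assume that
$\F$ has characteristic zero. Every residue field of $\pi_0S$ then has
characteristic zero.

By hypothesis the minimal complex representing $\pi_0S\otimes_SL$ is
finite, so $L$ has finite flat dimension. Corollary \ref{koszul}, with
$G=L$, shows that $A=\F\otimes_KS$ is bounded. Take a prime $\wp$ as in
Lemma \ref{amp} and put $A'=\F(\wp)\otimes_KS$. Then $\tp A'\leq h$.

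We compare $A$ with $A'$. Let $C$ be the finite minimal complex
representing $\pi_0S\otimes_SL_{S|K}$, and let $r_s$ be the rank of
$C_s\to C_{s-1}$ over $\F(\wp)$. By base change,
$$
\dim H^Q_s(A')=\dim H^Q_s(A)-r_s-r_{s+1}.
$$
Both algebras satisfy the hypotheses of Proposition \ref{rat}, so
$$
\tp A'=\tp A-\sum_sr_s(w_s+w_{s-1}).
$$
Here $w_s+w_{s-1}$ equals $0$ for $s$ odd and $-2$ for $s$ even. Hence
$\tp A\leq\tp A'\leq h$. By (K2), $H^Q_1(A)=0$ and
$H^Q_s(A)\cong D_s(S|R;\F)$ for $s\geq2$. Assertions (1)--(3) now follow
from Proposition \ref{rat}.

It remains to see that the bounds are attained. For $h=0$ take
$\Q[x]\to\Q$. For even $h\geq2$ let $R=\Q$, and let $S_h$ have minimal
model $\Q[z,y]$ with $|z|=h$ and $\partial y=z^2$. Then
$\pi_*S_h=\Q[z]/(z^2)$, and $H^Q_*(S_h)$ has a basis in degrees $h$ and
$2h+1$. So $S_h$ attains the bound in (1), and the tensor product of $h/2$
copies of $S_2$ attains the bound in (2). \done

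{\bf Note.} Theorem \ref{simp} fails if $R$ is not bounded. If $R$ is the
free $\Q$-algebra on a generator of even degree $a>0$, then $R\to\Q$ is
perfect and its homology is concentrated in degree $a+1$.
\bigskip

{\em Example.} Let $V$ be a non-discrete valuation ring of rank one, with
maximal ideal $\m$ and residue field $\F$. The ideal $\m$ is flat and
$\m=\m^2$, so $\m\otimes_V\F=0$ and $\F\otimes_V\F\simeq\F$. Put
$$
R=V[x]/(\m x)=V\oplus\F x\oplus\F x^2\oplus\cdots,\qquad I=(x),\qquad
S=R/I=V.
$$
The annihilator of $x$ is $\m\cong\m\otimes_VR$, which is a flat
$R$-module. So $R\to S$ is finitely presented and has flat dimension at
most $2$. The conormal module $I/I^2\cong\F$ has flat dimension $1$ over
$S$. Also $\F\otimes_VR\simeq\F[x]$, so base change gives
$D_s(S|R;\F)\cong D_s(\F|\F[x];\F)=0$ for $s\geq2$. Thus conditions
(2)--(5) of Theorem \ref{main} hold at $\m$. Condition (1) does not, since
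$I/I^2$ is not free. \done

\end{document}
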